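\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Span}{span}

\title{Reconstructing a Smooth Hypersurface from Unaligned Linear Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harris, Mazur and Pandharipande asked whether the $k$-plane sections of a smooth complex hypersurface of degree $d\ge3$ in $\PP^n$ vary maximally in moduli. Let $m$ be the least positive integer with $\binom{m+d-2}{d-1}>n+1$. For $k+1<m$ the sections are dense in the moduli space. We show that for $k+1\ge20m$ the answer is positive for every smooth hypersurface, in a strong form: a general section determines its position up to the automorphisms of the hypersurface, and the sections together determine the hypersurface. The bound on $k$ is optimal up to the factor $20$. It follows from a sharp estimate for the dimension of Fano schemes, whose proof has a step resembling the infinitesimal common line method of tomography.
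\end{abstract}

\section{Introduction}
Cutting with linear subspaces is a standard way of studying a projective hypersurface $X\subset\PP^n$. If each section is recorded only up to projective equivalence, the position of the cutting plane is lost, as it is in tomography with unknown viewing directions. Harris, Mazur and Pandharipande \cite{HMP} asked whether, for smooth $X$, the map which sends a $k$-plane to the class of its section has maximal rank. They proved that it is dominant if $n$ is very large compared with $k$ and the degree $d$, and Starr \cite{Sta} did so under an almost optimal bound.

On the side where the map should be generically finite, most of the work concerns hyperplanes. A general $X$ is treated in \cite{OV}. For arbitrary smooth $X$, maximal variation of hyperplane sections was proved for $d\ge n+3$ in \cite{PRT}, for $d\ge n+2$ in \cite{BM}, for $d\ge n+1$ in \cite{BP}, and recently for all $d\ge4$ in \cite{BMMN}; see also \cite{Bea,Fam}. In higher codimension, Patel \cite{Pat} asked when the map is generically injective and obtained results for general $X$. The best result known to us for arbitrary smooth $X$ is due to Patel, Riedl and Tseng \cite{PRT}. It gives maximal rank for $d\ge n+3$ and $k\ge\frac23n$, and needs still larger degrees for smaller $k$.

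Here we treat every degree $d\ge3$ and every smooth $X$. Let $m$ be the least positive integer such that
\begin{equation}\label{eq:m}
\binom{m+d-2}{d-1}>n+1,\qquad\text{so that}\qquad m\le\big((d-1)!\,(n+1)\big)^{1/(d-1)}+1 .
\end{equation}
We prove in Theorem~\ref{th:main} that for $k+1\ge20m$ the map is generically injective modulo the finite group of projective automorphisms of $X$, and that its image determines $X$. For $d\ge n+2$ this covers all $k\ge39$, and for cubics all $k\ge20\sqrt{2n+2}+19$. For $k+1<m$ the map is dominant with fibres of positive dimension, so only the factor $20$ can be improved. We do not decide the range $m\le k+1<20m$, in which maximal rank is known to fail in some cases.

The view of sections as slices in unknown position is suggested by the infinitesimal common line method of Elbau, Ritsch-Marte, Scherzer and Schmutz \cite{ERSS}. They centre their images and differentiate the condition that two slices agree on their intersection. This yields an overdetermined linear system for the unknown velocity of the object. We use two loosely analogous operations on linear spaces which move inside a hypersurface and share a common subspace (Section~\ref{sec:motion}). B\'ezout's theorem then limits the number of independent velocities, and hence the dimension of the family. Since an equivalence between sections of $\{F=0\}$ and $\{F'=0\}$ is a linear space in the hypersurface $F(y)=F'(y')$, the reconstruction follows (Section~\ref{sec:rec}). Differentiation along a family of planes also underlies the Grauert--M\"ulich argument in \cite{PRT}, but we do not use the stability of any sheaf.

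\section{Mathematical model}
We work over $\C$ and write $\GG(k,n)$ for the Grassmannian of $k$-planes in $\PP^n$, where $1\le k<n$. Let $X,X'\subset\PP^n$ be smooth hypersurfaces of degree $d\ge3$.

\begin{definition}
The \emph{section map} $\phi_k$ sends a plane $\Lambda\in\GG(k,n)$ transversal to $X$ to the class of $X\cap\Lambda$ in the moduli space of smooth hypersurfaces of degree $d$ in $\PP^k$ modulo projective equivalence.

An \emph{alignment} of an arbitrary $\Lambda\in\GG(k,n)$ with $X'$ is a projective linear embedding $\iota:\Lambda\to\PP^n$ with $\iota^{-1}(X')=X\cap\Lambda$ as schemes. It is \emph{global} if it extends to a projective transformation of $\PP^n$ which maps $X$ onto $X'$.
\end{definition}

\begin{theorem}\label{th:main}
Let $m$ be as in \eqref{eq:m}.
\begin{enumerate}
\item[(i)] If $k+1<m$, then $\phi_k$ is dominant.
\item[(ii)] If $k+1\ge20m$, then there is a closed subset of $\GG(k,n)$ of codimension at least $k+2-20m$ outside which every alignment with $X'$ is global.

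In particular, $\phi_k$ is generically finite, and its general fibre is an orbit of the group of projective automorphisms of $X$. If the planes in a Zariski dense subset of $\GG(k,n)$ can be aligned with $X'$, then $X$ and $X'$ are projectively equivalent.
\end{enumerate}
\end{theorem}

Part (i) is essentially Starr's theorem \cite{Sta} and is included to locate the threshold. Both parts are proved in Section~\ref{sec:rec}.

Until then, $V$ is a vector space of dimension $M\ge2$, and $\Phi$ is a form of degree $d=e+1\ge3$ on $V$ whose gradient $\nabla\Phi:V\to V^*$ vanishes only at the origin. We write
\[ s(i)=\binom{i+e-1}{e} \]
for the number of monomials of degree $e$ in $i$ variables. A \emph{frame} is a tuple $v=(v_1,\dots,v_J)\in V^J$, and $vx=\sum_i x_iv_i$ for $x\in\C^J$.

\begin{definition}
A \emph{family} is an irreducible closed subset $\cF\subset V^J$ which is invariant under $GL_J(\C)$. We denote by $\cF_i\subset V^i$ its projection to the first $i$ factors, $\cF_0$ being a point, and call
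\[ a_i=\dim\cF_i-\dim\cF_{i-1} \]
its \emph{increments}. Thus $\dim\cF=a_1+\dots+a_J$.
\end{definition}

Being closed, $\cF$ is stable under all $J\times J$ matrices. Hence $\cF_i=\{w\mid(w,0)\in\cF\}$ is again a family.

\begin{definition}
For a frame $v$ we define $\eta_\alpha(v)\in V^*$ by
\begin{equation}\label{eq:eta}
\nabla\Phi(vx)=\sum_\alpha\alpha(x)\,\eta_\alpha(v),
\end{equation}
where $\alpha$ runs over the monomials of degree $e$. If $\deg_i\alpha$ denotes the exponent of $x_i$, then $\eta_\alpha$ is homogeneous of degree $\deg_i\alpha$ in $v_i$. We use the reverse lexicographic order: $\beta>\alpha$ if $\deg_i\beta<\deg_i\alpha$ for the last $i$ at which the exponents differ. The \emph{pivots} of $v$ are the elements of
\[ \cB(v)=\big\{\alpha\mid\eta_\alpha(v)\notin\Span\{\eta_\beta(v)\mid\beta>\alpha\}\big\}. \]
\end{definition}

\begin{lemma}\label{le:basic}
For every family we have $M\ge a_1\ge\dots\ge a_J$. The set $\cB(v)$ takes a constant value $\cB$ on a dense open subset of $\cF$, and $\cB$ is strongly stable:
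\begin{equation}\label{eq:stable}
\alpha\in\cB,\quad x_j\mid\alpha,\quad i<j\quad\Longrightarrow\quad\alpha x_i/x_j\in\cB .
\end{equation}
\end{lemma}
\begin{proof}
In the function field of $\cF$, the number $a_i$ is the transcendence degree of $v_i$ over $v_1,\dots,v_{i-1}$. By permutation invariance it is also that of $v_{i+1}$ over $v_1,\dots,v_{i-1}$, which is at least $a_{i+1}$.

The set $\cB(v)$ determines, and is determined by, the dimensions of the spaces $\Span\{\eta_\beta(v)\mid\beta\ge\alpha\}$. These are all maximal on a dense open set. Moreover, $\cB(v)$ is the set of leading monomials of the space of forms $\{\langle\nabla\Phi(vx),u\rangle\mid u\in V\}$. If $v$ is in the open set, so is $vg$ for general $g\in GL_J(\C)$. Hence $\cB$ consists of the monomials of degree $e$ in a generic initial ideal. In characteristic zero such an ideal satisfies \eqref{eq:stable} by Galligo's theorem \cite[Theorems 15.20 and 15.23]{Eis}.
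\end{proof}

We write $\cB_i$ for the set of monomials in $\cB$ which involve only $x_1,\dots,x_i$, and $r_i=|\cB_i|$. The monomials in $x_1,\dots,x_i$ are larger than all others. For general $v\in\cF_i$, the covectors $\eta_\alpha(v)$ with $\alpha\in\cB_i$ therefore form a basis of the span of all gradients $\nabla\Phi(vx)$.

\section{Estimating the Motion of a Frame}\label{sec:motion}
We now bound the dimension of a family which moves inside the hypersurface $\Phi=0$.

\begin{assumption}\label{as}
We have $\Phi(vx)=0$ for all $v\in\cF$ and $x\in\C^J$, and the vectors of a general $v\in\cF$ are linearly independent. Furthermore, $m$ is a positive integer with $s(m)>M/2$.
\end{assumption}

There are three steps.
\begin{enumerate}
\item In Section~\ref{ss:common} we differentiate the equation $\Phi(vx)=0$ and find that $a_i\le M/2$ for $i\ge m$.
\item In Section~\ref{ss:centre} we compare frames which share a common subspace. We find that the early increments can exceed $M/2$ only if the later ones fall below it.
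\item In Section~\ref{ss:sum} we show that the loss outweighs the gain once $J\ge20m$.
\end{enumerate}

\subsection{The Velocity Identity}\label{ss:common}
We write a point of $\cF_l$ as $(w,y)$ with $w\in\cF_{l-1}$ and $y\in V$. As $y$ varies, the spans of these frames have the span of $w$ in common. The following identity expresses the velocity of $y$ through the velocity of the common part.

\begin{lemma}\label{le:common}
Under Assumption~\ref{as}, let $(z,\zeta)\in V^{l-1}\times V$ be tangent to $\cF_l$ at $(w,y)$. Then for every monomial $\alpha$ of degree $e$ in $x_1,\dots,x_l$,
\begin{equation}\label{eq:common}
\langle\eta_\alpha(w,y),\zeta\rangle=-\sum_{i<l,\ x_i\mid\alpha}\langle\eta_{\alpha x_l/x_i}(w,y),z_i\rangle .
\end{equation}
The right hand side is linear in $z$ and homogeneous of degree $1+\deg_l\alpha$ in $y$. For $\alpha=x_l^e$ the identity reads $\langle\nabla\Phi(y),\zeta\rangle=0$.
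\end{lemma}
\begin{proof}
Differentiating $\Phi(vx)=0$ gives $\langle\nabla\Phi(vx),\sum_{i<l}x_iz_i+x_l\zeta\rangle=0$. We insert \eqref{eq:eta} and take the coefficient of $\alpha x_l$.
\end{proof}

The next lemma is a dimension count in the spirit of those in \cite{HMP,Sta,BR}.

\begin{lemma}\label{le:count}
\begin{enumerate}
\item[(a)] For every family, $r_i<s(i)$ implies $a_i\le r_i$.
\item[(b)] Under Assumption~\ref{as},
\begin{equation}\label{eq:sandwich}
a_i\le r_i\le M-a_i\qquad\text{for }m\le i\le J.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:stable} we have $x_i^e\notin\cB$. For general $(w,y)\in\cF_i$, the solutions $\mu\in\C^{s(i)-1}$ of
\[ \nabla\Phi(y)=\sum_{\alpha\ne x_i^e}\mu_\alpha\eta_\alpha(w,y) \]
thus form an affine space of dimension $s(i)-1-r_i$. For fixed $(w,\mu)$, the right hand side has degree less than $e$ in $y$. Since $\nabla\Phi$ vanishes only at $0$, the equation has no solutions at infinity, and so it has finitely many solutions $y$. Counting the triples $(w,y,\mu)$ in both ways gives
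\[ \dim\cF_i+s(i)-1-r_i\le\dim\cF_{i-1}+s(i)-1 . \]

(b) At a general point of $\cF_i$, the tangent vectors $(0,\zeta)$ form a space of dimension $a_i$. By \eqref{eq:common} they are annihilated by all $\eta_\alpha$, whence $a_i\le M-r_i$. The inequality $a_i\le r_i$ follows from (a) unless $r_i=s(i)$. In that case $a_i\le M-s(i)<s(i)=r_i$.
\end{proof}

\subsection{Centring and Counting the Velocities}\label{ss:centre}
The identities \eqref{eq:common} will give linear relations between forms of degree $e$, with coefficients of lower degree. We need to know that few such relations can be pointwise independent. For $e\tau>1$ and $0<p\tau<1$ we put
\[ \omega_\tau(p)=\frac{-\log(1-p\tau)}{\log(e\tau)} . \]

\begin{lemma}\label{le:bezout}
Let $Y\subset V$ be an irreducible closed cone of dimension $D\ge1$, and let $R,T$ be finite-dimensional vector spaces. Let
\[ g:V\to R,\qquad A:V\to\operatorname{Hom}(R,T),\qquad B_1,\dots,B_\varepsilon:V\to T \]
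be homogeneous polynomial maps of degrees $e$, $1$ and $p_1,\dots,p_\varepsilon\ge1$, respectively. Suppose that $g$ has no zero on $Y\setminus\{0\}$ and that
\[ A(y)g(y)\in\Span\{B_1(y),\dots,B_\varepsilon(y)\}\qquad\text{for general }y\in Y. \]
Put $\delta=\dim R-D$, and let $\rho$ be the dimension of the span of $A(y)R$ and the $B_j(y)$ for general $y\in Y$. Then, for $1/e<\tau<1/\max\{1,p_1,\dots,p_\varepsilon\}$,
\[ \rho-\delta-\varepsilon\le\delta\,\omega_\tau(1)+\sum_{j=1}^\varepsilon\omega_\tau(p_j). \]
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

The lemma says nothing if some $p_j$ equals $e$. Terms of this degree do occur in \eqref{eq:common}, and we remove them by translating $y$ along the common subspace.

\begin{proposition}\label{pr:velocity}
Under Assumption~\ref{as}, let $m<l\le J$ and suppose that $x_l^e\notin\cB$. Let $t$ be the number of $\alpha\in\cB_l$ with $\deg_l\alpha=e-1$, and put
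\[ \Gamma=\{\gamma\in\cB_l\mid1\le\deg_l\gamma\le e-2\},\qquad p_\gamma=1+\deg_l\gamma . \]
If $1/e<\tau<1$ and $p_\gamma\tau<1$ for all $\gamma\in\Gamma$, then
\begin{equation}\label{eq:velocity}
a_{t+1}+a_l\le M+t+H_\tau,\qquad\text{where}\quad H_\tau=(r_{l-1}-a_l+t)\,\omega_\tau(1)+\sum_{\gamma\in\Gamma}\omega_\tau(p_\gamma).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:stable}, the monomials counted by $t$ are $x_1x_l^{e-1},\dots,x_tx_l^{e-1}$, and $t<l$.

\emph{The velocities.} Let $\mathcal U\subset\cF_l$ be the set of smooth points $v=(w,y)$ with linearly independent vectors and $\cB(v)=\cB_l$ at which the differentials of the two projections
\[ v\mapsto w,\qquad v\mapsto(v_1,\dots,v_t,y) \]
have the ranks $\dim\cF_{l-1}$ and $\dim\cF_{t+1}$. It is open, and dense by generic smoothness. It is also invariant under the substitutions
\begin{equation}\label{eq:subst}
y\mapsto\lambda y+\sum_{i\le t}\lambda_iv_i,\qquad\lambda\ne0 .
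\end{equation}
Indeed, these lie in $GL_l(\C)$ and are compatible with both projections. They preserve $\cB(v)$ because they replace each monomial by a non-zero multiple of itself plus smaller monomials.

We fix a general $w\in\cF_{l-1}$. Then $Y_0=\{y\mid(w,y)\in\mathcal U\}$ has dimension $a_l$. Let $\mathcal T$ be the space of tangent vectors $z$ of $\cF_{l-1}$ at $w$ with $z_1=\dots=z_t=0$. For $y\in Y_0$, every $z\in\mathcal T$ lifts to a tangent vector $(z,\zeta)$ of $\cF_l$ at $(w,y)$. Let $N_y\subset V$ be the space of all $\zeta$ which arise in this way. Its dimension is the rank of the second projection minus the rank of the projection to $\cF_t$, so
\begin{equation}\label{eq:N}
\dim N_y\ge a_{t+1}.
\end{equation}

\emph{The centring.} For $y\in Y_0$ we put
\[ R=\Span\{\eta_\alpha(w,y)\mid\deg_l\alpha=0\},\qquad R_y=\Span\{\eta_\alpha(w,y)\mid\deg_l\alpha\le e-2\}. \]
The space $R$ is independent of $y$ and has the basis $\eta_\alpha$, $\alpha\in\cB_{l-1}$. The $\eta_\gamma$ with $\gamma\in\Gamma$ extend it to a basis of $R_y$. The annihilator of $R_y$ consists of the $u\in V$ for which $x_l^{e-1}$ divides $\langle\nabla\Phi(vx),u\rangle$. Hence $R_y$ is not changed by \eqref{eq:subst}.

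Since $x_l^e$ is not a pivot, there are numbers $\mu_i$ with
\[ \nabla\Phi(y)-\sum_{i\le t}\mu_i\,\eta_{x_ix_l^{e-1}}(w,y)\in R_y . \]
Put $y'=y-\sum_{i\le t}\mu_iv_i$. Evaluating \eqref{eq:eta} at $x=(-\mu_1,\dots,-\mu_t,0,\dots,0,1)$ gives $\nabla\Phi(y')\in R_y=R_{y'}$. The set of centred points
\[ Y_1=\{y\in Y_0\mid\nabla\Phi(y)\in R_y\} \]
therefore satisfies $Y_1+\Span\{v_1,\dots,v_t\}=Y_0$. It is closed in $Y_0$, invariant under scaling, and does not contain $0$. Let $Y$ be the closure of a component of $Y_1$ of maximal dimension $D$. Then $Y$ is a cone, and \eqref{eq:sandwich} gives
\[ \max\{1,a_l-t\}\le D\le a_l\le a_{l-1}\le r_{l-1}=\dim R . \]

\emph{The relations.} The cone $\nabla\Phi(Y)$ has dimension at most $\dim R$, so a general complement of $R$ in $V^*$ meets it only in $0$. Let $\pi:V^*\to R$ be the projection along such a complement. Then $g=\pi\circ\nabla\Phi$ has no zero on $Y\setminus\{0\}$.

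Put $T=\mathcal T^*$, and let $b_\alpha(y)\in T$ be the right hand side of \eqref{eq:common}, regarded as a function of $z$. For all $y\in V$ we define $A(y):R\to T$ and $B_\gamma(y)\in T$ by
\[ A(y)\eta_\alpha=b_\alpha(y)\quad(\alpha\in\cB_{l-1}),\qquad B_\gamma(y)=b_\gamma(y)-A(y)\,\pi\eta_\gamma(w,y)\quad(\gamma\in\Gamma). \]
They are homogeneous of degrees $1$ and $p_\gamma$. For $y\in Y_0$, Lemma~\ref{le:common} shows that
\[ \Psi_y:R_y\to T,\qquad\Psi_y(\eta)(z)=\langle\eta,\zeta\rangle, \]
does not depend on the choice of the lift $(z,\zeta)$. It agrees with $A(y)$ on $R$ and maps $\eta_\gamma-\pi\eta_\gamma$ to $B_\gamma(y)$.

If $y\in Y_1$, then $\nabla\Phi(y)-g(y)$ is a combination of the $\eta_\gamma-\pi\eta_\gamma$, and $\Psi_y(\nabla\Phi(y))=0$ by the last statement of Lemma~\ref{le:common}. Thus $A(y)g(y)$ lies in the span of the $B_\gamma(y)$. Lemma~\ref{le:bezout} applies with $\varepsilon=|\Gamma|$ and $\delta=r_{l-1}-D\le r_{l-1}-a_l+t$. It shows that the rank $\rho$ of $\Psi_y$ at a general $y\in Y$ is at most $\delta+\varepsilon+H_\tau$. Consequently,
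\[ \dim\ker\Psi_y=r_{l-1}+\varepsilon-\rho\ge D-H_\tau\ge a_l-t-H_\tau . \]
As $\ker\Psi_y$ annihilates $N_y$, the claim follows from \eqref{eq:N}.
\end{proof}

\subsection{The Dimension of a Family}\label{ss:sum}
The error terms in \eqref{eq:velocity} are controlled by the amount by which $a_l$ falls short of $M/2$.

\begin{lemma}\label{le:errors}
Under Assumption~\ref{as}, let $l=6m\le J$ and $c=M/2-a_l$. Then $c\ge0$ and $x_l^e\notin\cB$. In the notation of Proposition~\ref{pr:velocity}, and with $t'=\min\{t,m\}$, we have
\[ t'm\le0.4\,c,\qquad t'M/2\le0.4\,mc, \]
and there is an admissible $\tau$ with $H_\tau\le12.5\,c$.
\end{lemma}
\begin{proof}
This is a count of monomials based on \eqref{eq:stable}. It is carried out in the Appendix.
\end{proof}

\begin{proposition}\label{pr:dim}
Under Assumption~\ref{as}, let $J\ge20m$. Then either $\cF\subset L^J$ for a linear subspace $L\subset V$ of dimension $M/2$ on which $\Phi$ vanishes, or
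\begin{equation}\label{eq:dim}
\dim\cF\le\frac{JM}2-(J+1-20m)\,c
\end{equation}
for some $c\ge\frac12$, where $c\ge1$ if $M$ is even.
\end{proposition}
\begin{proof}
We take $l$, $c$ and $t$ from Lemma~\ref{le:errors} and estimate the sum of the numbers $a_i-M/2$. The terms with $i\ge l$ are at most $-c$. Those with $m\le i<l$ are at most $0$ by \eqref{eq:sandwich}.

Consider the terms with $i<m$. If $t\ge m$, their sum is at most $t'M/2\le0.4\,mc$. If $t<m$, we use $a_i\le M$ for $i\le t$. For $i>t$, Proposition~\ref{pr:velocity} gives
\[ a_i-M/2\le a_{t+1}-M/2\le c+t+12.5\,c . \]
The sum is then at most $0.4\,mc+0.4\,c+13.5(m-1)c\le14\,mc$. In both cases
\[ \dim\cF-JM/2\le14\,mc-(J-6m+1)c, \]
which is \eqref{eq:dim}. Since $a_l$ is an integer, this proves the claim if $c>0$.

If $c=0$, then $t=0$ and \eqref{eq:velocity} gives $a_1\le M/2=a_l$. Hence $a_1=a_2=M/2$, and the inclusion $\cF_2\subset\cF_1\times\cF_1$ of irreducible closed sets is an equality. By $GL_2(\C)$-invariance, $L=\cF_1$ is closed under linear combinations. It is the required subspace.
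\end{proof}

In particular, we obtain a bound for the Fano scheme of $k$-planes. It complements the theorem of Beheshti and Riedl \cite{BR}, by which this scheme has the expected dimension for $n\ge2\binom{k+d-1}{k}+k$.

\begin{corollary}\label{co:fano}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d\ge3$, let $m$ be a positive integer with $2\binom{m+d-2}{d-1}>n+1$, and let $k+1\ge20m$. Then every irreducible component of the variety of $k$-planes in $X$ has dimension at most
\[ (k+1)\Big(\frac{n-1}2-k\Big). \]
Equality holds if and only if the component consists of all $k$-planes in a linear subspace of $X$ of dimension $(n-1)/2$.
\end{corollary}
\begin{proof}
Let $\cF$ be the closure of the set of bases of the planes in the component. Its dimension exceeds that of the component by $(k+1)^2$. We apply Proposition~\ref{pr:dim} with $J=k+1$ and $M=n+1$.
\end{proof}

For odd $n\ge2k+1$, the Fermat hypersurface attains the bound.

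\section{Reconstruction of the Hypersurface}\label{sec:rec}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $F$ and $F'$ be equations of $X$ and $X'$ on $E=\C^{n+1}$, and let $J=k+1$.

(i) We take $\Phi=F$ and $\cF=E^J$. Then $a_J=n+1\ge s(J)$, so Lemma~\ref{le:count}(a) forces $r_J=s(J)$. For general $v$, the forms $\langle\nabla F(vx),u\rangle$ with $u\in E$ are therefore all the forms of degree $e$ in $x$. It follows that the differential $z\mapsto\sum_ix_i\langle\nabla F(vx),z_i\rangle$ of the map $v\mapsto F(vx)$ is surjective onto the forms of degree $d$. Hence $\phi_k$ is dominant.

(ii) We take
\[ V=E\oplus E,\qquad\Phi(y,y')=F(y)-F'(y'). \]
The gradient of $\Phi$ vanishes only at the origin, and $s(m)>n+1=M/2$.

Suppose that $\Lambda$ has an alignment $\iota$ which is not global, and let $u\in E^J$ be any basis of $\Lambda$. We lift $\iota$ to a linear map and scale it so that the image $u'$ of $u$ satisfies $F(ux)=F'(u'x)$. Then $(u,u')$ belongs to the closed set
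\[ \{v\in V^J\mid\Phi(vx)=0\text{ for all }x\}. \]
Let $\cF$ be an irreducible component of this set through $(u,u')$. It is a family because $GL_J(\C)$ is connected, and it satisfies Assumption~\ref{as}. We claim that its image in $E^J$ under the first projection has codimension at least $J+1-20m$.

If \eqref{eq:dim} holds, this is clear, since $M$ is even and $\dim E^J=JM/2$. Otherwise $\cF\subset L^J$, where $\dim L=n+1$ and $\Phi|_L=0$. If $L$ projected onto the first summand $E$, it would be the graph of a linear map $G$ with $F=F'\circ G$. This map would be invertible, because $\nabla F$ vanishes on its kernel. As $u'=Gu$, the alignment $\iota$ would be global. So $L$ projects into a hyperplane of $E$, and the image of $\cF$ has codimension at least $J$. This proves the claim.

There are finitely many components. The bases of all planes with a non-global alignment therefore lie in a closed subset of $E^J$ of codimension at least $J+1-20m$. Since bases form a principal bundle over $\GG(k,n)$, the same bound holds for the closure of the set of these planes. This is the first assertion of (ii).

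The codimension is positive, so a Zariski dense set of planes which can be aligned with $X'$ contains one with a global alignment. For $X'=X$ we find that a general $\Lambda$ has the same section as $\Lambda'$ exactly if a projective automorphism of $X$ maps $\Lambda$ to $\Lambda'$. The group of these automorphisms is finite \cite{MM}.
\end{proof}

\begin{example}[The exceptional planes]
Let $X=X'$ be the Fermat hypersurface $y_0^d+\dots+y_n^d=0$, and let $\Lambda$ be a general $k$-plane in a general hyperplane of the form $y_1=\lambda y_0$. Every $(\xi_0,\xi_1)$ with $\xi_0^d+\xi_1^d=1+\lambda^d$ gives an alignment
\[ y\mapsto(\xi_0y_0,\xi_1y_0,y_2,\dots,y_n), \]
and only finitely many of these are global. Such planes form a set of codimension $k$. The codimension $k+2-20m$ in Theorem~\ref{th:main} can thus not be raised above $k$.
\end{example}

\begin{example}[The intermediate range]
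For $n=d=4$ we have $m=3$. Take $k=2$, so that $k+1=m$. Both $\GG(2,4)$ and the moduli space of plane quartics have dimension $6$. The plane sections of the Fermat quartic threefold are sums of five fourth powers. By Clebsch's classical observation, their $6\times6$ catalecticant matrix has rank at most $5$, which is false for a general quartic. Hence $\phi_2$ does not have maximal rank.
\end{example}

\section*{Conclusions and Outlook}
For every smooth hypersurface, the behaviour of the $k$-plane sections changes between $k+1=m$ and $k+1=20m$. Below this range, a general section of one hypersurface is a section of any other of the same degree and dimension. From its upper end on, the sections vary maximally in moduli and determine the hypersurface, and a general one determines its own position up to automorphisms.

We have not optimised the factor $20$, and part (ii) of Theorem~\ref{th:main} is empty if $n<20m$. A dimension count suggests that the exact transition occurs near $\binom{k+d}{d}=(k+1)(n+1)$. For the Fermat hypersurface, locating it amounts to the Alexander--Hirschowitz theorem on sums of powers \cite{AH}. For arbitrary smooth hypersurfaces it remains open.

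\appendix
\section{Appendix}
\subsection*{The Rank of a System of Relations}
We use two facts from intersection theory on an irreducible projective variety $W$. First, the number of isolated common zeros of $\dim W$ sections of globally generated line bundles is at most the intersection number of these bundles \cite[Theorem 12.2]{Ful}. Second, if $\PP(\mathcal E)$ is the bundle of lines in a vector bundle $\mathcal E$ of rank $b+1$ on $W$, then $c_1(\cO_{\PP(\mathcal E)}(1))^{b+h}$ pushes forward to the part of degree $h$ of the inverse of the total Chern class of $\mathcal E$ \cite[Sections 3.1 and 3.2]{Ful}.

\begin{proof}[Proof of Lemma~\ref{le:bezout}]
The map $g$ induces a finite morphism $\PP(Y)\to\PP(R)$, so $\delta\ge0$. Deleting a $B_j$ which at a general point depends on the others only strengthens the claim. We may thus assume that the $B_j(y)$ are independent for general $y$, and also that $h=\rho-\delta-\varepsilon\ge1$. After composing with a general linear map $T\to\C^\rho$, we may assume $\dim T=\rho$. On a dense open set $U\subset\PP(Y)$ the $B_j(y)$ are then independent, and
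\[ K_y=A(y)^{-1}\big(\Span\{B_1(y),\dots,B_\varepsilon(y)\}\big) \]
is a subspace of $R$ of codimension $h+\delta$ which contains $g(y)$.

For a general subspace $L\subset R$ of dimension $\delta+1$, the following statements hold.
\begin{itemize}
\item The set $Z=\{y\in\PP(Y)\mid g(y)\in L\}$ is cut out by $D-1$ forms of degree $e$. By Bertini's theorem it consists of $e^{D-1}\deg\PP(Y)$ distinct points, all in $U$.
\item The set $\Delta=\{y\in U\mid K_y\cap L\ne0\}$ has dimension at most $D-1-h$, because for fixed $y$ the condition on $L$ has codimension at least $h$. It contains $Z$, so $h\le D-1$.
\item We have $\dim(K_y\cap L)=1$ for all $y\in Z$. Indeed, the pairs $(y,L)$ with $y\in U$ and $g(y)\in L$ form an irreducible variety of the same dimension as the Grassmannian of the subspaces $L$. The pairs with $\dim(K_y\cap L)\ge2$ form a proper closed subset, since $K_y$ has codimension greater than $\delta$. This subset does not dominate the Grassmannian.
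\end{itemize}

On $\PP(Y)$ we consider the bundle
\[ \mathcal E=\big(L\otimes\cO(-1)\big)\oplus\bigoplus_j\cO(-p_j) \]
of rank $\delta+\varepsilon+1$ and the map $(A|_L,B_1,\dots,B_\varepsilon):\mathcal E\to T\otimes\cO$. Its kernel at $y\in U$ is isomorphic to $K_y\cap L$. Its components are $\rho$ sections of the globally generated bundle $\cO_{\PP(\mathcal E)}(1)$. Over $U$, their common zeros lie above $\Delta$, and there is exactly one above each point of $Z$.

We add $D-1-h$ general linear combinations of the forms which define $Z$. As $Z$ is finite, they cut $\Delta$ in a finite set containing $Z$. We now have $\rho+D-1-h=\dim\PP(\mathcal E)$ sections with at least $|Z|$ isolated common zeros. The two facts above yield
\[ e^{D-1}\deg\PP(Y)\le e^{D-1-h}\,\sigma_h\deg\PP(Y), \]
where $\sigma_h$ is the coefficient of $\xi^h$ in $\Pi(\xi)/(1-\xi)$ for
\[ \Pi(\xi)=(1-\xi)^{-\delta}\prod_j(1-p_j\xi)^{-1}=\sum_{i\ge0}\Pi_i\xi^i . \]
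Since $\Pi_i\ge0$ and $\tau<1$, we obtain
\[ e^h\le\sigma_h=\sum_{i\le h}\Pi_i\le\tau^{-h}\,\Pi(\tau). \]
Taking logarithms gives the claim.
\end{proof}

\subsection*{Counting Pivots}
\begin{proof}[Proof of Lemma~\ref{le:errors}]
We have $c\ge0$ by \eqref{eq:sandwich}. If $x_l^e$ were in $\cB$, then \eqref{eq:stable} would give $r_l=s(6m)\ge6s(m)>M$, which is impossible. Hence $r_l=r_{l-1}+|\Gamma|+t$. From \eqref{eq:sandwich} and $a_m\ge a_l$ we get
\begin{equation}\label{eq:budget}
|\cB_l\setminus\cB_m|=r_l-r_m\le2c,\qquad(r_{l-1}-a_l+t)+|\Gamma|=r_l-a_l\le2c .
\end{equation}
We call $x_{m+1},\dots,x_l$ the \emph{late} variables. There are $5m$ of them.

\emph{The bounds for $t'$.} For $i\le t'$ and a monomial $\beta$ of degree $e-1$ in the late variables, $x_i\beta$ lies in $\cB_l\setminus\cB_m$ by \eqref{eq:stable}. These products are distinct, and there are at least $5\binom{m+e-2}{e-1}$ choices of $\beta$. The binomial coefficient is at least $m$, and also at least $s(m)/m>M/(2m)$. Both bounds now follow from \eqref{eq:budget}.

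\emph{The bound for $H_\tau$ if $p_\gamma\le e/2$ for all $\gamma\in\Gamma$.} We take $\tau=4/(3e)$. For $1\le p\le e/2$ we have $\omega_\tau(p)\le\log3/\log\frac43<3.9$. Thus $H_\tau\le7.8\,c$ by \eqref{eq:budget}.

\emph{The bound for $H_\tau$ in the remaining case.} Now there is $\gamma\in\Gamma$ for which $q=\deg_l\gamma$ satisfies $e\le2q+1$. By \eqref{eq:stable}, we stay in $\cB_l$ if we replace the factor $x_l^q$ of $\gamma$ by any monomial of degree $q$ in $x_1,\dots,x_l$. Using $e+i\le2(q+i)$ for $i\ge1$, we find
\[ \binom{6m+q-1}{q}\le M<2s(m)=2\prod_{i=1}^{m-1}\frac{e+i}{i}\le2^m\binom{m+q-1}{q}, \]
that is,
\[ \prod_{i=0}^{q-1}\frac{6m+i}{m+i}<2^m . \]
All factors exceed $1$, and those with $i<m/2$ exceed $4$. Hence $q<m/2$, and so $e\le m$.

For any $q$ with $1\le q\le e-2$, let $\nu_q$ be the number of $\gamma\in\Gamma$ with $\deg_l\gamma=q$. Replacing $x_l^q$ in such a $\gamma$ by a monomial of degree $q$ in the late variables gives an element of $\cB_l\setminus\cB_m$. Each element arises at most $\binom eq$ times, since it has at most that many divisors of degree $q$. Therefore
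\[ \nu_q\le2c\,\binom eq\Big/\binom{5m+q-1}{q}\le2c\Big(\frac e{5m}\Big)^q\le2c\,5^{-q}. \]

We take $\tau=2/(2e-1)$. It is admissible because $p_\gamma\le e-1$, and it satisfies $e\tau=1+\tau/2$. The quotient $-\log(1-p\tau)/\log(1+\tau/2)$ increases with $\tau$, as its numerator is convex, its denominator is concave, and both vanish at $0$. For $p\le e-1$ we have $\tau\le2/(2p+1)$, and so
\[ \omega_\tau(p)\le\frac{\log(2p+1)}{\log\big(1+\frac1{2p+1}\big)} . \]
The right hand side is less than $3.9$ for $p=1$ and less than $8.9$ for $p=2$. For $p=q+1\ge3$ it is at most $(2q+4)\log(2q+3)\le(2q+4)q\le4q^2$. Thus $\omega_\tau(q+1)\le3.9+5q^2$ for $0\le q\le e-2$. With \eqref{eq:budget} we conclude that
\[ H_\tau\le3.9\cdot2c+5\sum_{q=1}^{e-2}q^2\nu_q\le7.8\,c+10\,c\sum_{q\ge1}q^25^{-q}=\Big(7.8+\frac{75}{16}\Big)c\le12.5\,c .\qedhere \]
\end{proof}

\end{document}
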